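# Motives with modulus and the modulus of a rational map

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $k$ be a perfect field, let $\bar X$ be a proper variety over $k$, and let $D$ be an effective Cartier divisor on $\bar X$ with smooth complement $X$. Kato and Russell [KR] defined the modulus $\mathrm{mod}(\varphi)$ of a morphism $\varphi$ from $X$ to a commutative algebraic group, extending the theory of Rosenlicht and Serre beyond curves. Kahn, Miyazaki, Saito and Yamazaki [KMSY3] later constructed a motive $M(\bar X,D)$, intended as the universal invariant of $X$ with ramification bounded by $D$. We compute the homology of this motive by algebraic cycles, and we show that the modulus it detects is the one of [KR].

For Voevodsky's motives, such computations rest on his theorem that the cohomology of a homotopy invariant presheaf with transfers is homotopy invariant [Vo]. The analogue for the cube $\square=(\mathbb P^1,\infty)$ is posed as a problem in [KMSY3, Introduction] and [BRS, Question 0.7]. We prove it on all normal crossing pairs, for presheaves that are left continuous in the modulus (Thm. 3.1). The proof works in every characteristic and uses no resolution of singularities. It has the following consequences.

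1. For every proper pair, however singular its boundary, motivic homology agrees with Suslin homology with modulus up to an arbitrarily small change of the divisor (Thm. 3.2).
2. The cohomology of every reciprocity sheaf, for example an algebraic group or a Hodge–Witt sheaf, is representable by a motive with modulus (Cor. 3.3).
3. For a normal crossing pair, $\varphi$ factors through the zeroth homology of $M(\bar X,D)$ if and only if $\mathrm{mod}(\varphi)\le D$ (Thm. 3.5).
4. In characteristic $p$, this homology is in general not the Chow group with modulus of Kerz and Saito. Over a finite field, for a normal crossing pair, it is Russell's logarithmic Chow group (Thm. 3.6, 8.6).

The closest earlier result is Saito's [Sa, Thm. 0.6]. It treats semipure sheaves and the cohomology of one smooth model, whereas morphisms of motives involve all blow-ups in the boundary. Representability was proved for Hodge, Witt and Hodge–Witt cohomology by Kelly–Miyazaki [KM], Koizumi [Ko] and Shiho [Sh], using resolution of singularities. Koizumi, Miyazaki and Saito [KMS] represent all reciprocity sheaves in a different category, built from normal crossing pairs only. Rational divisors and left continuity come from this line of work. The Suslin homology of curves with modulus was computed in [RY]. With some choices of coefficients the theory reduces to Voevodsky's [Ma].

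Our method is to replace the tower of blow-ups by a Berkovich space and to use local symbols on the Berkovich line. Related arguments appear in Bartenwerfer's work on metric cohomology [Ba] and in Scholze's Berkovich motives [Sc]. Prop. 5.3 is modelled on the rigidity theorems of Suslin, Gabber and Gillet–Thomason.

Two things are not proved. In characteristic $p$ we do not obtain Thm. 3.1 on pairs with singular boundary. Over a general field we do not determine the zeroth homology more precisely than in 3.4.

The theorems are stated in §3. The proof of Thm. 3.1 occupies §4–§7. In §8 we return to the modulus of a rational map.

## 2. Presheaves on pairs

**2.1.** A *pair* $\mathcal X=(\bar X,D)$ consists of a separated $k$-scheme of finite type and a positive rational multiple $D$ of an effective Cartier divisor, such that the *interior* $X=\bar X-D$ is smooth. A morphism to $\mathcal Y=(\bar Y,E)$ is a finite correspondence from $X$ to $Y$ such that the closure of each component is proper over $\bar X$ and satisfies $D\ge E$ on its normalization. Put

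$$\mathcal X^\lambda=(\bar X,\lambda D),\qquad \mathcal X\otimes\mathcal Y=(\bar X\times\bar Y,D+E),\qquad \mathcal X\times U=\mathcal X\otimes(U,\emptyset).$$

The pair is *normal crossing* if $\bar X$ is smooth and the support of $D$ has simple normal crossings. A *blow-up* of $\mathcal X$ is a proper morphism to $\bar X$ which is an isomorphism over $X$, equipped with the pull-back of $D$. It is an isomorphism of pairs.

In [KMSY1], [KMSY2] the divisors are integral. Since $\mathcal X\mapsto\mathcal X^\lambda$ preserves morphisms and coverings, their sheaf theory applies to rational divisors as well. We evaluate presheaves on function fields and henselizations by passing to the limit.

**2.2.** A *presheaf* is an additive presheaf of abelian groups on pairs. It is *cube invariant* if $F(\mathcal X)=F(\mathcal X\otimes\square)$ for all $\mathcal X$. We call it *continuous* if it satisfies the following conditions.

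(a) Let $\bar X'$ be a compactification of $\bar X$ with Cartier boundary $\Sigma$, and let $D'$ be an effective extension of $D$. Then $F(\mathcal X)=\varinjlim_mF(\bar X',D'+m\Sigma)$.

(b) $F(\mathcal X)=\varinjlim_{\lambda\uparrow1}F(\mathcal X^\lambda)$.

Condition (a) is called M-reciprocity in [Sa], and (b) is left continuity. Both pass to kernels, cokernels and sheafification; for the last point see [KMSY2, Thm. 2].

Put $F^\circ(\mathcal X)=F(X,\emptyset)$. We call $F$ *semipure* if $F\to F^\circ$ is injective. Let $\mathcal F$ be the Nisnevich sheaf associated with $X\mapsto F(X,\emptyset)$.

**2.3.** Let $R\Gamma(\mathcal X,F)$ be the direct limit, over all blow-ups of $\mathcal X$, of the Nisnevich cohomology of $F$. It computes Ext from the representable sheaf $\mathbb Z_{\rm tr}(\mathcal X)$ [KMSY1, Thm. 2]. It satisfies Nisnevich descent, commutes with filtered colimits, and vanishes above degree $\dim X$. We have $R\Gamma(\mathcal X,F^\circ)=R\Gamma(X,\mathcal F)$ [KMSY2].

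**2.4.** The category $\underline{\mathbf M}\mathbf{DM}^{\rm eff}$ is the derived category of sheaves on integral pairs, localized at the maps $\mathcal X\otimes\square\to\mathcal X$. It contains the category $\mathbf{MDM}^{\rm eff}$ of proper pairs as a full subcategory [KMSY3]. Let $M(\mathcal Y)$ be the class of $\mathbb Z_{\rm tr}(\mathcal Y)$.

Let $C_*F$ be the normalized complex of the cubical presheaf $F(-\otimes\square^n)$. Its homology presheaves are cube invariant, and they are continuous if $F$ is. The map $F\to C_*F$ is an isomorphism of motives. If $I$ is a fibrant resolution of $F$, then $C_*I$ satisfies descent and is cube invariant. Hence

$$\mathrm{Hom}(M(\mathcal X),F[q])=H^q(C_*I(\mathcal X))\tag{2.4.1}$$

(compare [KMSY3, Thm. 5.2.4]). In particular, if $R\Gamma(\mathcal X\otimes\square^n,F)=R\Gamma(\mathcal X,F)$ for all $n$, this group is $H^q(\mathcal X,F)$.

**2.5.** We use the following results for a cube invariant $F$ satisfying (a).

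(i) $\mathcal F$ is a reciprocity sheaf, and its restriction maps to dense open subsets are injective [Sa, Thms. 0.1, 0.2].

(ii) If $F$ is semipure, then $H^0(\square_\kappa,F)=F(\kappa)$ for every function field $\kappa$ [Sa, Thm. 0.4].

(iii) $PGL_2(k)$ acts trivially on $H^*(X\times\mathbb P^1,\mathcal F)$. This follows from the projective bundle formula [BRS, Thm. 6.3].

## 3. The theorems

**Theorem 3.1.** *Let $F$ be a continuous cube invariant presheaf. For every normal crossing pair $\mathcal X$ and every $q$,*

$$H^q(\mathcal X,F)\xrightarrow{\ \sim\ }H^q(\mathcal X\otimes\square,F).$$

The proof is completed in §7. In characteristic $0$ every pair is isomorphic to a normal crossing pair, so the conclusion then holds for all $\mathcal X$.

**Theorem 3.2.** *Let $\mathcal Y$ be any proper pair, and let $\mathcal X$ be an integral normal crossing pair. Then*

$$\varinjlim_{\lambda\downarrow1}H^q(\mathcal X,C_*\mathbb Z_{\rm tr}(\mathcal Y^\lambda))\xrightarrow{\ \sim\ }\varinjlim_{\lambda\downarrow1}\mathrm{Hom}(M(\mathcal X),M(\mathcal Y^\lambda)[q]).$$

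*Proof.* The presheaf $\mathbb Z^+_{\rm tr}(\mathcal Y)=\bigcup_{\lambda>1}\mathbb Z_{\rm tr}(\mathcal Y^\lambda)$ is continuous. So Thm. 3.1 applies to the homology presheaves of $C_*\mathbb Z^+_{\rm tr}(\mathcal Y)$ on each $\mathcal X\otimes\square^n$. The cohomological dimension is finite, so it applies to the complex as well. Now use 2.4. ∎

**Corollary 3.3.** *For every reciprocity sheaf $\mathcal F$ there is an object $F$ of $\mathbf{MDM}^{\rm eff}$ such that $\mathrm{Hom}(M(X,\emptyset),F[q])=H^q(X_{\rm Nis},\mathcal F)$ for all smooth $X$ and all $q$.*

*Proof.* A section $a\in\mathcal F(X)$ has modulus $\mathcal X$ if it takes equal values at $0$ and $1$ on every morphism $(U,\emptyset)\otimes\square\to\mathcal X$. By the definition of a reciprocity sheaf, every section has some proper modulus. For proper $\mathcal X$, let $F(\mathcal X)$ consist of the sections having modulus $\mathcal X^\lambda$ for some $\lambda<1$. Extend $F$ by 2.2 (a). Then $F$ is continuous and $F(X,\emptyset)=\mathcal F(X)$. The homotopy $(x,t,\tau)\mapsto(x,t\tau)$ shows that $F$ is cube invariant. Apply Thm. 3.1 and 2.4. ∎

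**3.4.** Define the Suslin homology and the motivic homology of a proper pair by

$$H_i^S(\mathcal X)=H_i(C_*\mathbb Z_{\rm tr}(\mathcal X)(k)),\qquad H_i^M(\mathcal X)=\mathrm{Hom}(\mathbb Z[i],M(\mathcal X)).$$

Let $h_i^S$ and $h_i^M$ be the corresponding Nisnevich sheaves on smooth schemes. For $\lambda<1$ we have $\mathbb Z_{\rm tr}(\mathcal X)\subset\mathbb Z_{\rm tr}^+(\mathcal X^\lambda)\subset\mathbb Z_{\rm tr}(\mathcal X^\lambda)$. So Thm. 3.2 gives maps

$$H_i^S(\mathcal X)\to H_i^M(\mathcal X)\to H_i^S(\mathcal X^\lambda)\to H_i^M(\mathcal X^\lambda),\tag{3.4.1}$$

in which each composite of two consecutive arrows is the natural map. The same holds for the sheaves. In particular, the pro-groups $\{H_i^S(\bar X,nD)\}_n$ and $\{H_i^M(\bar X,nD)\}_n$ are isomorphic.

For integral $D$, the group $H_0^S(\mathcal X)$ is the Chow group $\mathrm{CH}_0(\bar X|D)$ of [KS]. Its relations are the divisors of functions $f\equiv1 \bmod D|_C$ on normalized curves $C$. For smooth $\bar X$, Russell's group $\mathrm{CH}_0^{\log}(\mathcal X)$ is defined by the weaker congruence modulo $(D-D_{\rm red})|_C+(D|_C)_{\rm red}$ [Ru].

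In the next two theorems, $\mathcal X$ is an integral normal crossing pair with $\bar X$ projective and connected. They are proved in §8.

**Theorem 3.5.** *Let $G$ be a smooth connected commutative algebraic group, and let $\varphi:X\to G$ be a morphism. The induced map $\mathbb Z_{\rm tr}(X)\to G$ factors through $h_0^M(\mathcal X)$ if and only if $\mathrm{mod}(\varphi)\le D$.*

**Theorem 3.6.** *If $k$ is finite, then $H_0^M(\mathcal X)\cong\mathrm{CH}_0^{\log}(\mathcal X)$. The characters of finite order of this group are the elements of $H^1_{\text{ét}}(X,\mathbb Q/\mathbb Z)$ with Swan divisor $\le D-D_{\rm red}$.*

## 4. The boundary of a pair

**4.1.** Let $X^{\rm an}$ be the Berkovich space of $X$ for the trivial absolute value on $k$. Let $\mathcal H(x)$ be the completed residue field at $x$. If $x$ has a center on $\bar X$, let $|D(x)|\in(0,1]$ be the absolute value of a local equation of $D$. It equals $1$ exactly when the center lies in $X$.

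Suppose $\mathcal Y$ is proper. A finite correspondence $Z$ is a morphism $\mathcal X\to\mathcal Y$ if and only if $|E|\ge|D|$ at all points of $Z^{\rm an}$ centered on $\bar X$. This condition is unchanged when absolute values are raised to a positive power.

Fix $r\in(0,1)$. Let $\partial\mathcal X$ be the compact set of points centered on $\bar X$ at which $|D|=r$.

**Lemma 4.2.** *Let $\mathcal Y$ be proper, let $n\le1$, and let $Z:(X,\emptyset)\otimes\square^n\to\mathcal Y$ be a morphism. Let $\tau$ be the coordinate of $\square$, with $\tau=0$ if $n=0$. Let $0<\rho<\rho'<1$. Suppose $|E|\max(1,|\tau|)\ge\rho'$ on $Z^{\rm an}$ over a neighbourhood of $x\in X^{\rm an}$. Then there is a proper pair $\mathcal X$ with interior $X$ such that $|D(x)|>\rho$ and $Z$ is a morphism $\mathcal X\otimes\square^n\to\mathcal Y$.*

*Proof.* For a sufficiently large divisor $D_0$ on a compactification of $X$, the correspondence $Z$ is a morphism. We may assume $|D_0(x)|<1$.

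Consider the $\mathbb Q$-Cartier divisors $D$ supported on the boundary of normal blow-ups. On the compact set $\{|D_0|=|D_0(x)|\}$, the functions $\log|D|$ form a $\mathbb Q$-vector lattice which separates points and contains a nonzero constant. They are therefore dense in the continuous functions. Choose $D$ such that, on this set, $|D|\le\rho'$ everywhere, $|D|\le|D_0|$ outside the given neighbourhood, and $|D(x)|>\rho$. The criterion of 4.1 applies. ∎

**4.3.** A *valued ring* is a local ring which is a filtered colimit of smooth $k$-algebras, with an absolute value on its residue field which is trivial on $k$. Valued fields over $k$ are examples.

Another example is $A_x=\varinjlim\mathcal O(X')$, where $(X',x')$ runs over the étale neighbourhoods of $x\in X^{\rm an}$ with $\mathcal H(x')=\mathcal H(x)$. This is a henselian noetherian local ring. Its residue field is henselian and dense in $\mathcal H(x)$.

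For a presheaf $F$ and a valued ring $A$, put

$$F[A]_\rho=\varinjlim F(\mathcal Y),\qquad F[A]=F[A]_r.$$

The limit is over proper pairs $\mathcal Y$ and points $y\in Y(A)$ with $|E|>\rho$ at the closed point. By Lemma 4.2 it is filtered, and for $A=A_x$ the étale neighbourhoods are cofinal.

Let $a\in F(\mathcal Y)$, and let $Z$ be a finite flat $A$-scheme over $Y$ with $|E|>\rho$ at all points above the closed point. Lemma 4.2 defines $a(Z)\in F[A]_\rho$.

The maps $X'^{\rm an}\to X^{\rm an}$ above are local isomorphisms at $x'$ [Be, Thm. 3.4.1]. So the groups $F[A_x]$ are the stalks of a sheaf $F^\sharp$ on $X^{\rm an}$, whose local sections come from the groups $F(\mathcal X')$.

**Proposition 4.4.** *Let $Q$ be continuous with $Q^\circ=0$. Then $R\Gamma(\mathcal X,Q)\cong R\Gamma(\partial\mathcal X,Q^\sharp)$, compatibly with morphisms of total spaces that preserve the divisor.*

*Proof.* Let $U$ be étale over a blow-up of $\bar X$, with the induced divisor. By continuity, a section of $Q(U)$ extends to a proper pair $(\bar U',D')$ with $|D'|>r$ on $\partial U$. This defines a map $Q(U)\to R\Gamma(\partial U,Q^\sharp)$.

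The target is unchanged by blow-ups. It also satisfies Nisnevich descent. Indeed, let $V\to U$ be étale and an isomorphism over a closed subset $Z$. Since complete valuation rings are henselian, $\partial V\to\partial U$ identifies the open subsets of points centered on $Z$, together with their completed residue fields. So it identifies their cohomology with compact supports.

It remains to show that our map is locally a quasi-isomorphism. We use two facts, for $U=\operatorname{Spec}R$ with $D$ a multiple of $\operatorname{div}(d)$.

First, every open covering of $\partial U$ is refined by a covering $\{\partial U_j\}$, where the $U_j$ form an affine covering of a blow-up. This is the usual description of rational domains.

Second, let $X'$ be affine and étale over $R[1/d]$. An analytic section of $X'$ over $\partial U$ is a point with values in $\hat R[1/d]$. By Elkik's approximation theorem [El], it has values in $R^h[1/d]$, where $R^h$ is the henselization along $d$. So it is defined on the interior of an étale neighbourhood $V$ of $\{d=0\}$. Suppose $X'$ is the interior of a proper pair $\mathcal X'$ with $|D'|>r$ along the section. Then 4.1 shows that we obtain a morphism $V\to\mathcal X'$.

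By the first fact, cohomology classes of positive degree vanish locally. By both facts, sections of $Q^\sharp$ come locally from $Q$, and sections of $Q$ with zero germs vanish locally. On the interior both sides are zero. ∎

## 5. Reciprocity on the boundary

**5.1.** In §5 and §6, $F$ is continuous and cube invariant. Let $F'$ and $F''$ be the kernel and cokernel of $F\to F^\circ$, and let $Q$ be either of them. Prop. 4.4 applies to $Q$.

A germ of $Q$ is represented by a section $a\in F(\mathcal Y)$, with $\mathcal Y$ proper and $Y$ affine and connected, together with a radius $\rho$.

- For $Q=F'$, we have $\rho=r$, and $a$ vanishes in $F(Y,\emptyset)$.
- For $Q=F''$, the section $a$ is arbitrary, and $\rho\le r$ is so small that $|E|>\rho$ at the point considered.

In both cases $a(Z)\in Q[A]$ is defined whenever $|E|>\rho$ on the closed fibre of $Z$. Moreover,

$$a(Z)=0\quad\text{if }|E|=1\text{ on the closed fibre of }Z.\tag{5.1.1}$$

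For $F''$ this is clear. For $F'$ it holds because $a$ vanishes on $\mathcal Y^m$ for some $m$.

Fix $b_1=1,b_2,\dots,b_l\in\mathcal O(Y)$ with $|E|^{-1}\le\max|b_j|$ on $Y^{\rm an}$. High powers of algebra generators will do.

**Lemma 5.2.** *Let $A$ be a valued ring and $\bar C$ a proper $A$-scheme. Let $C\subset\bar C$ be a schematically dense affine open subset which is a flat local complete intersection curve over $A$, with a morphism $C\to Y$. Let $I$ be an ideal defining the closed set $\bar C-C$, such that $b_jI\subset\mathcal O_{\bar C}$. Let $\sigma_0,\sigma_1$ be sections of a line bundle $L$ with $\sigma_1-\sigma_0\in H^0(IL)$.*

*Let $B$ be the set of points of the analytic closed fibre which lie outside $C$ or satisfy $|E|\le\rho$. Suppose $|b_j(\sigma_1-\sigma_0)|<|\sigma_0|$ on $B$ for all $j$. Then $a(\operatorname{div}\sigma_0)=a(\operatorname{div}\sigma_1)$.*

*Proof.* Let $Z$ be defined by $(1-\tau)\sigma_0+\tau\sigma_1=0$. The section $\sigma_0$ has no zero on $\bar C-C$, so $Z\subset C\times\mathbb A^1$. Thus $Z$ is finite and flat over $\mathbb A^1_A$.

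On $Z$ we have $1/\tau=-(\sigma_1-\sigma_0)/\sigma_0$. So $b_j/\tau$ is regular along $\bar C-C$. After spreading $A$ out to a smooth scheme $T$, this shows that $Z$ is a morphism $(T,\emptyset)\otimes\square\to\mathcal Y$.

By compactness and properness, the hypothesis remains true for some $\rho'>\rho$ over a neighbourhood of the given point of $T^{\rm an}$. At a point of $Z$ over this neighbourhood, either $|E|>\rho'$, or $|\tau|>\max|b_j|\ge|E|^{-1}$. Now apply Lemma 4.2 and cube invariance. ∎

**Proposition 5.3.** (1) *The germ of $\mathrm{pr}_1^*a-\mathrm{pr}_2^*a$ in $Q^\sharp$ vanishes at each point of the diagonal of $(Y\times Y)^{\rm an}$ where $|E|>\rho$.*

(2) *Let $A$ be a complete valued field or a ring $A_x$. Then $y\mapsto a(y)\in Q[A]$ is locally constant on $\{y\in Y(A):|E(y)|>\rho\}$.*

(3) *The map $Q[A_x]\to Q[\mathcal H(x)]$ is injective.*

*Proof.* (1) Let $A$ be the ring attached to the point. The two projections give $y_0,y_1\in Y(A)$ with the same reduction. We must show $a(y_0)=a(y_1)$.

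We may assume that $\bar Y$ is projective of dimension $d$, with an ample line bundle $L$. Let $w\in Y$ be a closed point specializing the common reduction. Choose sections $s_0$ of $L$ and $s_i$ of $L^{n_i}$ ($1\le i\le d$), after replacing $L$ by a power, with these properties:

- $s_0(w)\ne0$, and the $x_i=s_i/s_0^{n_i}$ are regular parameters at $w$;
- $s_0$ and any $d-1$ of the other sections have no common zero on $\bar Y-Y$.

This can be done successively, avoiding finitely many generic points at each step.

By Hensel's lemma we can pass from $y_0$ to $y_1$ by changing one coordinate at a time. So assume $x_j(y_0)=x_j(y_1)=c_j$ for $j\ne i$. Let $C\subset Y_A$ be defined by $s_j=c_js_0^{n_j}$ for $j\neq i$, and let $\bar C$ be its closure in $\bar Y_A$. The zeros of $s_0$ on $\bar C$ lie over the finite subscheme $\Gamma=\{s_0=0,\ s_j=0\ (j\ne i)\}$ of $Y$. Hence the fibres of $\bar C$ have dimension at most one. So $C$ is a flat local complete intersection curve, and it is smooth along $y_0$ and $y_1$.

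Choose $I$ as in Lemma 5.2. Let $\sigma_0$ be the section $s_0^n$ of $L^n(y_0)$, so that it vanishes along $y_0$. For large $n$, there is $\theta\in H^0(IL^n(y_0))$ which is invertible along $y_1$. Put

$$\sigma_1=\sigma_0-(\sigma_0/\theta)(y_1)\,\theta .$$

This section vanishes along $y_1$ and equals $\sigma_0$ on the closed fibre. So Lemma 5.2 applies. The zeros other than $y_0$ and $y_1$ specialize to $\Gamma$, and they contribute nothing by (5.1.1).

(2) The germ in (1) vanishes on an open set. If $(y,y')\in(Y\times Y)(A)$ lies over a point $w$ of this set, it factors through $A_w$. Hence $a(y)=a(y')$.

(3) Suppose $a(y)$ vanishes in $Q[\mathcal H(x)]$. Then the corresponding section of $Q$ dies under some map $g:Y'\to Y$ of interiors, where $y$ lifts to $y'\in Y'(\mathcal H(x))$ with $|E'(y')|>r$. Approximate $y'$ by $y''\in Y'(A_x)$. By (2), $a(y)=a(g(y''))=0$. ∎

The next proposition is an analytic form of Rosenlicht's reciprocity law. It involves only the behaviour of a function on an open subset of the curve.

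**Proposition 5.4.** *Let $H$ be a complete, nontrivially valued field, and let $C$ be a smooth affine curve over $H$ with a morphism to $Y$. Let $\Omega\subset C^{\rm an}$ be an open set on which $|E|>\rho$, and let $\Omega'\subset\Omega$ be compact. There is $\eta>0$ such that $a(\operatorname{div}g)=0$ in $Q[H]$ for every meromorphic function $g$ on $\Omega$ with $|g-1|<\eta$ outside $\Omega'$.*

*Proof.* We may assume that $C$ is connected and $\Omega\neq\emptyset$. Let $\bar C$ be the normal compactification, and choose $I$ as in Lemma 5.2. Choose a sum $\Gamma$ of distinct separable closed points of $\Omega$ such that $H^1(\bar C,\mathcal L)=0$, where $\mathcal L=I(\Gamma)$.

A compact strictly analytic domain in $\bar C^{\rm an}$, other than the whole curve, has the form $\{|h|\le1\}$ for a rational function $h$ [FM]. So we can cover $\bar C^{\rm an}$ by affinoids $T_1=\{|h|\le c\}$ and $T_2=\{|h|\ge c\}$ such that $T_1\subset\Omega$ and $T_2$ is disjoint from $\Omega'\cup\Gamma$.

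The difference map $\mathcal L(T_1)\oplus\mathcal L(T_2)\to\mathcal L(T_1\cap T_2)$ is a surjection of Banach spaces. For small $\eta$, the map $(u_1,u_2)\mapsto u_2-gu_1$ is a small perturbation of it. By the open mapping theorem and successive approximation, we can solve

$$u_2-gu_1=g-1,\qquad \|u_i\|\le c'\eta,$$

with $c'$ independent of $g$. The functions $g(1+u_1)$ and $1+u_2$ glue to a rational function $G$ on $\bar C$. For small $\eta$ we have $|b_j(G-1)|<1$ on $T_2$. Lemma 5.2 gives $a(\operatorname{div}G)=0$.

Now $\operatorname{div}G=\operatorname{div}g+\Gamma'-\Gamma$, where $\Gamma'$ is the zero divisor of $1+u_1$ as a section of $\mathcal O(\Gamma)$ on $T_1$. By the implicit function theorem, $\Gamma'$ arises by moving each point $P$ of $\Gamma$ slightly in $C(H(P))$. By Prop. 5.3 (2) and transfer from $H(P)$ to $H$, we get $a(\Gamma')=a(\Gamma)$ for small $\eta$. ∎

## 6. Local symbols on the projective line

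Let $x\in X^{\rm an}$ be a point with nontrivial absolute value, and put $H=\mathcal H(x)$. Let $\Lambda=\mathbb P^{1,\rm an}_H$ be the fibre of $(X\times\mathbb P^1)^{\rm an}$ over $x$, with coordinate $z$.

**Proposition 6.1.** *The translation $\gamma(z)=z+1$ acts trivially on $H^*(\Lambda,Q^\sharp)$.*

**6.2.** We recall the structure of the tree $\Lambda$. The value group of $H$ has finite rational rank, so every segment contains points of type 3. Such a point $\xi$ has the form $\{|f|=c\}$, where $f$ is an irreducible polynomial and $c\notin|H^\times|^{\mathbb Q}$. We can take the coefficients of $f$ in $A_x$. The two sides of $\xi$ are $\{|f|<c\}$ and $\{|f|>c\}$. The annuli $\{c_1<|f|<c_2\}$ around $\xi$ form a basis of its neighbourhoods.

Cutting $\Lambda$ at finitely many points of type 3 gives a closed covering without triple intersections. Such coverings refine every open covering. Hence $H^q(\Lambda,Q^\sharp)=0$ for $q\ge2$. Also $H^1$ is generated by the Čech classes $[\xi,a]$, where $a$ is a germ at a single cut $\xi$.

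Call a section on an open set $\Omega\subset\Lambda$ *elementary* if it comes from one representative as in 5.1, with $Y$ étale over $X\times\mathbb P^1$, through a lift of $\Omega$ to $Y^{\rm an}$. Every section is locally elementary.

Let $H'/H$ be a complete extension. A section $a$ on $\Omega$ has a value $a(Z)\in Q[H']$ on each divisor $Z$ of $\mathbb P^1_{H'}$ lying over $\Omega$. If $a$ is elementary, Prop. 5.4 gives the following statement for meromorphic functions on $\Omega_{H'}$.

(∗) If $g_n/g\to1$ uniformly outside a compact subset, then $a(\operatorname{div}g_n)=a(\operatorname{div}g)$ for large $n$.

**6.3.** A *circle* is a set $\Theta=\{|h|=1\}$, where $h=f^m/e$ with $f$ as above and $e\in A_x^\times$. There are circles arbitrarily near $\xi$ on both sides. Let $a$ be elementary near $\Theta$, and let $\phi\in H'(z)^\times$ have no zero or pole near $\Theta$. The functions

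$$g_n=\frac{\phi+h^n}{1+h^n}$$

tend to $\phi$ inside $\Theta$ and to $1$ outside, locally uniformly away from $\operatorname{div}\phi$. Define the *local symbol* $(a,\phi)_\Theta$ as the value of $a$ on the part of $\operatorname{div}g_n$ in a thin collar of $\Theta$. By Prop. 5.4 this is independent of $n$ for large $n$.

Let $R$ be a region bounded by disjoint circles $\Theta_i$, and let $a$ be elementary near its closure. Put $\epsilon_i=1$ if $R$ lies inside $\Theta_i$, and $\epsilon_i=-1$ otherwise. Then

$$a(\operatorname{div}\phi|_R)+\sum_i\epsilon_i(a,\phi)_{\Theta_i}=0.\tag{6.3.1}$$

To see this, put $k_i=g_{n,i}/\phi$ if $\epsilon_i=1$ and $k_i=1/g_{n,i}$ otherwise. Then $k_i$ tends to $1$ on the side of $R$ and to $1/\phi$ on the other side. So $g=\phi\prod k_i$ tends to $1$ near the boundary of the union of $R$ and the collars. By (∗), the value of $a$ on its divisor there is zero. Again by (∗), the $i$-th collar contributes $\epsilon_i(a,\phi)_{\Theta_i}$, and the rest of $R$ contributes $a(\operatorname{div}\phi|_R)$.

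**6.4.** *Proof of Prop. 6.1.* Put $\phi_t=(z-t)/(z-t-1)$, with $\phi_\infty=1$. We regard a point $t\in\Lambda$ as a rational point over $H'=\mathcal H(t)$. By Prop. 5.3 (3), a germ at $t$ is determined by its value in $Q[H']$.

Let $b\in H^0(\Lambda,Q^\sharp)$ and fix $t$. Cut $\Lambda$ along circles avoiding $\operatorname{div}\phi_t$, into regions near which $b$ is elementary. Summing (6.3.1) over the regions gives $b(\operatorname{div}\phi_t)=0$. Thus $b(t)=b(\gamma t)$, and $\gamma^*b=b$.

Now consider a class $[\xi,a]$. Let $\Delta$ be the closed bounded side of $\xi$. It is a Galois orbit of discs of one radius, so $\gamma\Delta$ is equal to $\Delta$ or disjoint from it. Choose circles $\Theta^-$ and $\Theta^+$ just inside and just outside $\xi$, in an annulus on which $a$ is elementary. If $\gamma\Delta\ne\Delta$, take this annulus disjoint from $\gamma^{\pm1}\Delta$.

Cut $\Lambda$ at $\xi$ and $\gamma^{-1}\xi$. To the closed piece containing $\infty$ assign $\Theta^-$, and to each bounded piece assign $\Theta^+$. For $t$ in a piece, neither $t$ nor $t+1$ lies on the assigned circle.

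Take $n$ large and fixed. By compactness, the divisor of $(\phi_t+h^n)/(1+h^n)$ avoids the boundary of a thin collar for all $t$ near the piece. This divisor belongs to a finite flat algebraic family in $t$. Its part in the collar splits off over each henselian ring $A_t$. So evaluating $a$ on that part defines a section of $Q^\sharp$ near the piece.

We may take $n$ so large that, at the cut points $t$, these sections have the values $(a,\phi_t)_{\Theta^\mp}$. By (6.3.1), their difference at a cut point is the value of $a$ on the part of $[t]-[t+1]$ between the two circles. So the coboundary of these sections is $[\xi,a]-\gamma^*[\xi,a]$. ∎

**Corollary 6.5.** *For every pair $\mathcal T$, we have $i_0^*=i_\infty^*$ on $H^*(\mathcal T\times\mathbb P^1,F)$. The restriction of any class to $\mathcal T\times\mathbb A^1$ is the pull-back of its value at $\infty$.*

*Proof.* The conjugates of $\gamma$ generate $PSL_2(\mathbb Z)$. So $\alpha(z)=1/(1-z)$ and $\beta(z)=-1/z$ act trivially on $H^*(\Lambda,Q^\sharp)$. Consider the operator

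$$\Pi=\alpha^*+\alpha^{*2}-\beta^*.$$

The map $\partial(\mathcal T\times\mathbb P^1)\to\partial\mathcal T$ is a map of compact spaces with fibres $\Lambda$. By Prop. 4.4 and proper base change, $\Pi$ is bijective on the cohomology of $F'$ and of $F''$. It is bijective on the cohomology of $F^\circ$ by 2.5 (iii). By the five lemma it is bijective on that of $F$.

Now $\alpha$ permutes $0,1,\infty$ cyclically, and $\beta$ interchanges $0$ and $\infty$. Hence $(i_0^*-i_\infty^*)\Pi=0$, which gives the first assertion. For the second, replace $\mathcal T$ by $\mathcal T\times\mathbb A^1$ and pull back by $(t,z)\mapsto z+t$. ∎

## 7. Toric pairs

**7.1.** Let $F$ be continuous and cube invariant. A *toric pair* is a tensor product, over a function field $\kappa$, of pairs $(\mathbb A^1,\mu[0])$, $(\mathbb A^1,\emptyset)$ and $(\mathbb G_m,\emptyset)$. Call a pair $\mathcal S$ *good* if $F(\mathcal S)\to H^0(\mathcal S,F)$ is surjective and $H^q(\mathcal S,F)=0$ for $q>0$. For a polynomial $P$ in $z$, we write $a(P)$ for $a(\operatorname{div}P)$.

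**Lemma 7.2.** *Let $\mathcal S$ be toric, and suppose $\mathcal S_{\kappa'}$ is good for every function field $\kappa'\supset\kappa$. Then $\mathcal S\times U$ is good for $U=\mathbb A^1$ and $U=\mathbb G_m$.*

*Proof.* Suppose a class on $\mathcal S\times U$ vanishes over $U-Z$, with $Z$ finite. By Mayer–Vietoris it extends to a class on $\mathcal S\times\mathbb P^1$ which vanishes at $\infty$. By Cor. 6.5 it is zero. Thus restriction to the generic point of $U$ is injective, for any base pair. This proves the vanishing for $q>0$.

Let $b\in H^0(\mathcal S\times U,F)$ and put $W=\mathbb P^1-U$. Over some $U-Z$, the section $b$ comes from a section $a\in F(\mathcal S\otimes(\mathbb P^1,N(Z+W)))$.

Let $T$ be smooth and affine, and let $\phi$ be a unit on $T\times N(Z+W)$ which equals $1$ at $\infty$. By the Chinese remainder theorem, $\phi$ is the restriction of a ratio $P/P'$ of monic polynomials of equal degree which are units along $Z$ and $W-\infty$. By cube invariance, applied to the linear homotopy,

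$$\langle\phi\rangle=a(P)-a(P')\in F(\mathcal S\times T)$$

depends only on $\phi$. Write $\langle\phi\rangle=\langle\phi\rangle_Z+\langle\phi\rangle_W$ according to the two components. For $\phi=(z-t')/(z-t)$ we obtain

$$b(t')-b(t)-\langle\phi\rangle_W=\langle\phi\rangle_Z.$$

The left side is defined on $U\times U$. Put $t'=t+s$ and work over $\kappa(s)$. Then $\phi=1-s/(z-t)$, so the right side is defined for all $t\in\mathbb P^1$ outside $Z\cup(Z-s)$. It vanishes at $t=\infty$.

The two sides therefore glue to a section over $\mathbb P^1_{\kappa(s)}$, which is zero by Cor. 6.5. By the injectivity above, $b(t')=b(t)+\langle\phi\rangle_W$ on $U\times U$. Setting $t=1$ shows that $b$ comes from $F(\mathcal S\times U)$. ∎

**Lemma 7.3.** *Let $\mathcal S$ be toric. In each of the following cases, $F(V_1)\oplus F(V_2)\to F(W)$ is surjective, where $W=V_1\cap V_2$.*

(1) *$V_1=\mathcal S\times\mathbb A^1$ and $V_2=\mathcal S\otimes(\mathbb P^1-0,\infty)$.*

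(2) *$V_1$ and $V_2$ are the standard charts of the blow-up of $\mathcal S\otimes(\mathbb A^2,\mu[x=0]+\mu'[y=0])$ along $x=y=0$, where $\mu>0$ and $\mu'\ge0$.*

*Proof.* In both cases the interior of $W$ will be a product with $\mathbb G_m$. We denote the coordinate of $\mathbb G_m$ by $z$ on the target of a correspondence and by $t$ on its source. Put $\phi=z-t$, and let $h_1,h_2$ be monomials of degree $m$ in $z$. The ratio

$$G=\frac{(\phi+h_1)(1+h_2\phi)}{\phi(1+h_1)(1+h_2)}\qquad\text{satisfies}\qquad G-1=\frac{(1-\phi)(h_1-h_2\phi)}{\phi(1+h_1)(1+h_2)}.$$

Let $a\in F(W)$, and extend it to a proper pair $\mathcal Y$. Suppose the linear homotopy between the numerator and denominator of $G$ is a morphism $W\otimes\square\to\mathcal Y$. Then

$$a=a(1+h_2\phi)+a(\phi+h_1)-a(1+h_1)-a(1+h_2).\tag{7.3.1}$$

We arrange that the first term extends to $V_1$ and the other terms extend to $V_2$.

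(1) It suffices here to extend $a$ to $\mathcal S\otimes(\mathbb P^1,N[0]+N[\infty])$. Take $h_1=h_2=z^m$ with $m>N$. Then $G-1$ vanishes to order at least $N$ at $0$ and $\infty$, so (7.3.1) holds. For $|t|\le1$, the roots of $1+z^m\phi$ have absolute value $1$. For $|t|\ge1$, the roots of $\phi+z^m$ have absolute value $|t|^{1/m}$. The criterion of 4.1 gives the required extensions.

(2) Write $(\mu,\mu')=\nu(e,e')$ with coprime integers $e,e'$, and put $T=x^ey^{e'}$. Choose a monomial $z=x^iy^j$ with $ej-e'i=1$, taking $z=y$ if $\mu'=0$. In these coordinates the divisor is the pull-back of the divisor $D$ of $\mathcal S\otimes(\mathbb A^1_T,\nu[0])$. Let $d$ be a monomial on this base whose divisor is a positive multiple of $D$.

Put $q=(i+j)/(e+e')$ and $u=|z|/|T|^q$. Number the charts so that $u\le1$ on $V_1$, $u\ge1$ on $V_2$, and $u=1$ on $W$. On $V_2$, the coordinate is bounded between two fixed powers of $|d|$.

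By 2.2 (b), we can choose $\mathcal Y$ with $|E|\ge|D|^\lambda$ on $W$ for some $\lambda<1$. By compactness and homogeneity, there is a rational $\varepsilon>0$ such that

$$|E|\ge|D|\quad\text{on the annulus}\quad |d|^{3\varepsilon}\le u\le|d|^{-3\varepsilon}.$$

Everywhere over the base we have a bound $|E|\ge(|d|w)^N$, where $w=\min(u,u^{-1})$. For large and divisible $m$, take

$$h_1=(zT^{-q}d^{-\varepsilon})^m,\qquad h_2=(zT^{-q}d^{\varepsilon})^m .$$

Over $V_1$, the roots of $1+h_2\phi$ satisfy $|h_2z|=1$. Over $V_2$, the roots of $\phi+h_1$ satisfy $|h_1|=|t|$. For large $m$ all these roots lie in the annulus, as do those of $1+h_1$ and $1+h_2$. So the terms of (7.3.1) extend as required.

Finally, over $W$ and outside the annulus, the formula for $G-1$ gives

$$|G-1|\le|d|^{-N'}w^{-1}\,(|d|^{\varepsilon}w^{1/3})^m,$$

with $N'$ independent of $m$. For large $m$ this is at most $|E|$. On the homotopy we have $|\tau|=|G-1|^{-1}$. Hence $|E|\max(1,|\tau|)\ge|D|$ everywhere on it, and (7.3.1) holds. ∎

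**Proposition 7.4.** *Suppose that $F^\circ=0$, or that $F$ is a semipure sheaf. Then every toric pair is good.*

*Proof.* Fields are good. By Lemma 7.2, so are toric pairs with empty divisor.

Consider $(\mathbb A^1_\kappa,\mu[0])$. The sheaf defined by $F$ on this curve receives a map from the one for the empty divisor, and this map is an isomorphism away from $0$. So $H^1$ vanishes. If $F$ is a sheaf, nothing more is needed.

If $F^\circ=0$, then $H^0$ is the stalk at $0$. Represent a germ by $a\in F(C,\mu[P])$, where $(C,P)$ is an affine étale neighbourhood of $0$ with coordinate $x$. Choose a finite map $g:C\to\mathbb A^1$ with $g\equiv x$ to high order at $P$. Then $g_*a\in F(\mathbb A^1,\mu[0])$. The branches of $g$ away from $P$ contribute zero to its germ. The branch at $P$ contributes the germ of $a$, by Prop. 4.4 and Prop. 5.3 (2). So the pair is good. By Lemma 7.2, so are all toric pairs with one boundary component.

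We now use induction on the number of boundary components. In Lemma 7.3 (2), denote the pair being blown up by $V$. The charts have multiplicities $(\mu+\mu',\mu')$ and $(\mu,\mu+\mu')$. The overlap $W$ is toric with a single boundary component besides those of $\mathcal S$.

Suppose $V$ and $W$ are good. By Mayer–Vietoris, $H^q(V_i,F)=0$ for $q>0$. Given $b\in H^0(V_1,F)$, use Lemma 7.3 to write $b|_W=a_1+a_2$ with $a_i\in F(V_i)$. Then $b-a_1$ and $a_2$ glue to a section over $V$, which comes from $F(V)$. So $V_1$ is good, and likewise $V_2$.

By Euclid's algorithm, every pair of positive rational multiplicities is reached from some $(\nu,0)$ by finitely many such steps. This completes the induction. ∎

**7.5.** *Proof of Thm. 3.1.* The assertion is stable under extensions and depends only on the sheafification of $F$. So it suffices to treat $F'$ and the sheafification $F_1$ of $F/F'$.

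The sheaf $F_1$ is continuous and semipure. It is also cube invariant. Indeed, by 2.5 (i), a section on $\mathcal X\otimes\square$ is determined by its restrictions to $\square_\kappa$ at the generic points of $X$. These are constant by 2.5 (ii). We may therefore assume that Prop. 7.4 applies to $F$.

Let $\mathcal S$ be toric. Cover $\mathcal S\otimes\square$ as in Lemma 7.3 (1). The charts and their overlap are good, so the lemma gives $H^q(\mathcal S\otimes\square,F)=0$ for $q>0$.

Let $b\in H^0(\mathcal S\otimes\square,F)$, represented on the two charts by $a_1$ and $a_2$. For large $n$ put

$$g=\frac{z^{n+1}-z^n+1}{z^{n+1}+1}.$$

Its divisor lies in $\mathbb G_m$. The function $gz/(z-1)$ is congruent to $1$ to high order at $\infty$, so $a_1(1)-a_1(0)=a_1(\operatorname{div}g)$. The function $g$ is congruent to $1$ to high order at $0$ and to first order at $\infty$, so $a_2(\operatorname{div}g)=0$. Hence $b(0)=b(1)$.

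This equality is local on $\mathcal S$, so it also holds with $\mathcal S\otimes\square$ in place of $\mathcal S$. Apply it to the pull-back of $b$ by the multiplication $\square\otimes\square\to\square$. We find that $b$ is constant. Thus the complex

$$\mathcal E(\mathcal X)=\operatorname{Cone}\big(R\Gamma(\mathcal X,F)\to R\Gamma(\mathcal X\otimes\square,F)\big)$$

vanishes on toric pairs.

Finally, let $u$ be a point of codimension $c$ on a normal crossing pair. We show by induction on $c$ that $\mathcal E$ with supports in $u$ vanishes. Since $k$ is perfect, the henselization at $u$ is that of a toric pair $\mathcal S$ with total space $\mathbb A^c_{k(u)}$ at the origin. By induction and coniveau, $\mathcal E(\mathcal S)$ is the direct sum of the terms with supports in the closed points of $\mathbb A^c_{k(u)}$. Since $\mathcal E(\mathcal S)=0$, the term at the origin vanishes. By coniveau again, $\mathcal E$ vanishes on every normal crossing pair. ∎

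## 8. The modulus of a rational map

Let $\mathcal X$ be an integral proper pair. Let $\mathcal M=C_*I$ be the complex of (2.4.1) for $\mathbb Z_{\rm tr}(\mathcal X)$, and let $\delta\in H^0\mathcal M(\mathcal X)$ be the class of the identity.

**Lemma 8.1.** *The map $\mathbb Z_{\rm tr}(X)\to h_0^M(\mathcal X)$ is a surjection of sheaves.*

*Proof.* The presheaf $J=\mathbb Z_{\rm tr}(\mathcal X)/\mathbb Z^+_{\rm tr}(\mathcal X)$ satisfies $J^\circ=0$. On each blow-up of $\square^n_\kappa$ it is supported in dimension $n-1$. So $H^q(\square^n_\kappa,J)=0$ for $q\ge n$. By (2.4.1), the motive of $J$ has no cohomology in degrees $\ge0$ over function fields.

For a cube invariant complex with transfers and Nisnevich descent, the cohomology sheaves on smooth schemes inject into their generic stalks [CTHK, §§5, 6.2]. So the cohomology sheaves of this motive vanish in degrees $\ge0$. Now apply Thm. 3.2 to $\mathbb Z^+_{\rm tr}(\mathcal X)$. ∎

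Let $R=\kappa\{x,y\}$ be the henselization of the plane at the origin, and let $N\ge1$. Put $R'=R[S]/(y-x^NS)$, so that $R'/(x)=\kappa[S]$.

**Lemma 8.2.** *Let $a\in H^0\mathcal M(\operatorname{Spec}R,N[x=0])$ vanish on the line $y=0$. Then its restriction to $R[1/x]$ extends to a class on $(\operatorname{Spec}R',\emptyset)$ which vanishes on $\operatorname{Spec}\kappa[S]$.*

*Proof.* Put $\mathcal L=(\mathbb A^1_x,N[0])$, $\mathcal L'=(\mathbb A^1_x,\emptyset)$ and $\mathcal P=\mathcal L\otimes\square_y$. Let $\mathcal P'$ be the blow-up of $\mathbb A^1\times\mathbb P^1$ in the ideal $(x^N,y)$, with the polar divisor of $S=y/x^N$ as its divisor. Then $\mathcal P'\cong\mathcal L'\otimes\square_S$. The natural morphism $\mathcal P\to\mathcal P'$ is an isomorphism away from the origin.

Restriction to $y=0$, respectively $S=0$, gives a square

$$\begin{matrix}\mathcal M(\mathcal P')&\to&\mathcal M(\mathcal P)\\ \downarrow&&\downarrow\\ \mathcal M(\mathcal L')&\to&\mathcal M(\mathcal L).\end{matrix}$$

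It is homotopy cartesian, because both vertical maps are quasi-isomorphisms. Its total fibre localizes to a complex of Nisnevich sheaves on $\mathbb A^1\times\mathbb P^1$ supported at the origin. So the square remains cartesian over $R$.

Hence $a$ lifts to a class on $\mathcal P'_R$ vanishing on $S=0$. The exceptional curve, with its induced divisor, is $\square_\kappa$. The restriction of the lift to it is therefore constant, and so it is zero. ∎

**8.3.** Suppose $\bar X$ is smooth, and let $v$ be a generic point of $D$, of multiplicity $n$. Write its henselian local ring as $O=\kappa\{x\}$, with fraction field $K$. Let $\partial$ be a $\kappa$-linear form on $\Omega^1_O(\log)\otimes\kappa$. Choose a separating transcendence basis $(c_i)$ of $\kappa$, and define $\iota:O\to R$ by

$$\iota(c_i)=c_i+\partial(dc_i)\,y,\qquad \iota(x)=x\,(1+\partial(d\log x)\,y).$$

Then $\iota$ agrees modulo $y$ with the inclusion $O\subset R$. For $N\ge n$, Lemma 8.2 applies to $\iota^*\delta-\delta$. We conclude:

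(∗∗) Let $h_0^M(\mathcal X)\to\mathcal G$ be a map of sheaves, and let $\varphi\in\mathcal G(X)$ be the image of $\delta$. Then $\iota^*\varphi-\varphi$ extends to $R'$ and vanishes modulo $x$.

We compute this difference for Witt vectors; compare the use of dilatations in [AS]. For $f\in K^\times$, we have $\iota(f)=f(1+\eta)$ in $R'[1/x]$, where

$$\eta\equiv\partial(d\log f)\,x^NS \pmod{x^{N+1}}.$$

Every component of the Witt vector $[1+\eta]-1$ is congruent to $\eta$ modulo $\eta^2$. So the components of $[\iota f]-[f]$ are $f^{p^j}\eta$ up to higher terms, for $j=0,1,\dots$.

Let $l\in\mathrm{fil}^F_NW_m(K)$, in the notation of [KR, 2.2]. Write $\bar\theta_N(l)=\sum_jF^j\otimes\omega_j\otimes x^{-N}$ as in [KR, 4.6]. Applying the preceding calculation to each component shows that $\iota^*l-l\in W_m(R')$, and that

$$\iota^*l-l\equiv V^{m-1}\Big(\sum_j(\partial(\omega_j)S)^{p^j}\Big)\pmod x.\tag{8.3.1}$$

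The map $\bar\theta_N$ is injective on $\mathrm{fil}^F_N/\mathrm{fil}^F_{N-1}$ [KR, 4.6]. So if $l\notin\mathrm{fil}^F_{N-1}$, the right side is nonzero for some $\partial$.

In characteristic $0$, let $l\in K$ have a pole of order $N$. The reduction of $\iota^*l-l$ is $\partial(x^Ndl)S$, which is again nonzero for some $\partial$.

**8.4.** *Proof of Thm. 3.5.* Suppose that $\varphi$ factors through $h_0^M(\mathcal X)$. Apply 8.3 at a generic point $v$ of $D\otimes\bar k$. As in [KR, 3.2], write $\varphi=g+l$, where $g\in G(O)$ and $l$ is a $K$-point of the affine part of $G$. Embed the unipotent part in a sum of Witt vector groups, or of additive groups in characteristic $0$. Let $l_i$ be the resulting components of $l$.

Let $N$ be minimal such that all $l_i$ lie in the $N$-th step of the filtration. By definition, $\mathrm{mod}_v(\varphi)\le N+1$. Suppose $N\ge n$. The contributions of $g$ and of the toric part to $\iota^*\varphi-\varphi$ are regular on $R'$ and trivial modulo $x$. Then (8.3.1), or its analogue in characteristic $0$, contradicts (∗∗). Hence $\mathrm{mod}_v(\varphi)\le n$.

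For the converse, choose $\lambda<1$ such that $\lambda D$ is strictly larger than $D-D_{\rm red}$ on each component of $D$. On a normal curve $C$, a congruence modulo $\lambda D|_C$ then implies the congruence defining $\mathrm{CH}_0^{\log}$.

Over an algebraically closed field, a map of modulus $\le D$ kills the relations of $\mathrm{CH}_0^{\log}$ [Ru, §3]. The modulus does not increase under extension of the ground field [KR, Lemma 8.1]. Testing homotopies at geometric generic points, we find that $\varphi$ factors through $h_0^S(\mathcal X^\lambda)$. Compose with the map $h_0^M(\mathcal X)\to h_0^S(\mathcal X^\lambda)$ of (3.4.1). ∎

**8.5.** *Proof of Thm. 3.6.* With $\lambda$ as above, Lemma 8.1 and (3.4.1) give surjections

$$\mathrm{CH}_0(\bar X|D)\to H_0^M(\mathcal X)\to H_0^S(\mathcal X^\lambda)\to\mathrm{CH}_0^{\log}(\mathcal X).$$

By [KS], and [BKS] for $p=2$, the first group is finitely generated, and each of its characters of finite order comes from some $\chi\in H^1_{\text{ét}}(X,\mathbb Q/\mathbb Z)$.

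Suppose that such a character factors through $H_0^M(\mathcal X)$. Let $Z$ be a correspondence from a smooth scheme $U$ to $X$ whose motivic class is zero. Then $Z^*\chi$ is trivial at all closed points of $U$, so it vanishes by Chebotarev's theorem. By Lemma 8.1, $\chi$ defines a map from $h_0^M(\mathcal X)$ to the Nisnevich sheaf $H^1_{\text{ét}}(-,\mathbb Q/\mathbb Z)$.

Suppose $\chi$ has Swan conductor $N\ge n$ at $v$. Its $p$-primary part is represented by some $l\in\mathrm{fil}_NW_m(K)$ with nonzero refined Swan conductor $\omega\otimes x^{-N}$ [KR, 4.8, 4.9]. Its prime-to-$p$ part contributes zero to $\iota^*\chi-\chi$, by Hensel's lemma. By (8.3.1), the reduction of $\iota^*\chi-\chi$ is the Artin–Schreier class of $\partial(\omega)S$ on $\mathbb A^1_\kappa$. This is nonzero for some $\partial$, contradicting (∗∗). So the Swan divisor of $\chi$ is at most $D-D_{\rm red}$.

Conversely, suppose $\chi$ satisfies this bound. Its Swan divisor on any curve $C$ is at most $(D-D_{\rm red})|_C$ [Hu, Prop. 6.2]. By class field theory for curves, $\chi$ factors through $\mathrm{CH}_0^{\log}(\mathcal X)$.

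The finitely generated groups $H_0^M(\mathcal X)$ and $\mathrm{CH}_0^{\log}(\mathcal X)$ thus have the same characters of finite order. So the surjection between them is bijective. ∎

**8.6.** We end with an example showing that the change of divisor in Thm. 3.2 is necessary. Let $k$ be algebraically closed of characteristic $p$. Take

$$\bar X=\mathbb P^1_u\times\mathbb P^1_y,\qquad D=p[u=\infty]+2[y=\infty],\qquad\varphi=yu^p:X\to\mathbb G_a.$$

Along $u=\infty$ we have $\bar\theta_p(\varphi)=dy\otimes u^p\ne0$. So the modulus of $\varphi$ there is $p+1$. By Thm. 3.5, $\varphi$ does not factor through $h_0^M(\mathcal X)$.

On the other hand, consider a point of a normal curve over an algebraically closed field, at which $u$ and $y$ have poles of orders $e,e'\ge0$, not both zero.

- If $e'>0$, the pole of $\varphi$ has order less than $pe+2e'$.
- If $e'=0$, let $y_0$ be the value of $y$. Then $\varphi=(y_0^{1/p}u)^p+(y-y_0)u^p$ lies in $\mathrm{fil}^F_{pe-1}$.

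So $\varphi|_C$ has modulus at most $D|_C$ on every curve $C$. By [KR, Prop. 6.3], $\varphi$ factors through $h_0^S(\mathcal X)$.

By Lemma 8.1, there is a correspondence $Z$ from a smooth scheme whose motivic class is zero and which satisfies $\varphi(Z)\ne0$. Specializing at a suitable $k$-point, we see that

$$\mathrm{CH}_0(\bar X|D)\to\mathrm{Hom}(\mathbb Z,M(\bar X,D))$$

is not injective.

The example also shows that condition 2.2 (b) cannot be dropped from Thm. 3.1. If the theorem held for the presheaf that assigns to each pair the sections of $\mathbb G_a$ having that modulus, then $\varphi$ would factor through $h_0^M(\mathcal X)$. To our knowledge, the related failure of blow-up invariance in characteristic $p$ was first noticed by Rülling and Saito.
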